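\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sym}{\operatorname{sym}}

\title[The Keating--Snaith law near the central point]{The Keating--Snaith law for quadratic twists near the central point, without the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that the $L$-functions of the quadratic twists of an elliptic curve obey the log-normal law of Keating and Snaith, as a full asymptotic, once the central point is moved by a generic amount far smaller than the spacing between zeros. At the central point itself we give an unconditional lower bound, of the conjectured order, for the distribution of $L'(\frac12,E_d)$ among twists of odd sign. For twists of even sign the conjecture remains open, and we show that it is equivalent to the rarity of zeros extremely close to $\frac12$.
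\end{abstract}

\maketitle

\section{Introduction}

\noindent Keating and Snaith \cite{KS} predicted that Selberg's central limit theorem for $\log|\zeta(\frac12+it)|$ has a counterpart for the central values in a family of $L$-functions. Two kinds of zeros stand in the way of a proof: zeros off the critical line, and zeros abnormally close to the central point. When a mollified second moment is available, a zero density estimate disposes of the first kind. This is how Hough \cite{Ho} obtained unconditional limit theorems just to the right of $\frac12$ in two families. For the quadratic twists of an elliptic curve no such density estimate is known. The second moment was evaluated by Li \cite{Li}, but without the power saving needed to insert a mollifier. In this paper we remove the first obstacle for this family, in the neighborhood of the central point.

Let $E$ be an elliptic curve over $\mathbb Q$ of conductor $N$, and write $L(s,E)=\sum a(n)n^{-s}$ with $|a(n)|\le d(n)$. The letter $d$ is reserved for fundamental discriminants coprime to $2N$. The twist $E_d$ has $L$-function $L(s,E_d)=\sum a(n)\chi_d(n)n^{-s}$, and
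$$
\Lambda(s,E_d)=Q_d^{s}\,\Gamma(s+\tfrac12)L(s,E_d)=\epsilon_E(d)\Lambda(1-s,E_d),\qquad Q_d=\frac{\sqrt N|d|}{2\pi}.
$$
Let $\cE^{\pm}(X)$ be the set of $d$ with $X<|d|\le2X$ and $\epsilon_E(d)=\pm1$. For a function $f\ge0$ and a bounded open interval $I$, put
$$
\mathcal N^{\pm}(f;I)=\frac1{|\cE^\pm(X)|}\Big|\Big\{d\in\cE^{\pm}(X):\ \frac{\log f(d)+\frac12\log\log X}{\sqrt{\log\log X}}\in I\Big\}\Big|,
$$
and let $\mu$ be the standard Gaussian measure. The Keating--Snaith conjecture asserts that, for fixed $I$ and $X\to\infty$,
\begin{equation}\label{KS}
\mathcal N^+\big(L(\tfrac12,E_d);I\big)=\mu(I)+o(1).
\end{equation}
For odd twists the same is expected of $L'(\frac12,E_d)/\log X$.

Radziwi{\l\l} and Soundararajan proved the upper bound in \eqref{KS} for half-lines $(\alpha,\infty)$ in \cite{RS1}; see also \cite{Hua} for derivatives. In \cite{RS2} they obtained the lower bound $\frac14\mu(I)+o(1)$ on the Generalized Riemann Hypothesis. Smith's work \cite{Sm}, with the $2$-converse theorem announced in \cite{O1}, shows that almost all of these central values and derivatives are non-zero. It does not prevent them from being about as small as $|d|^{-1/2}$.

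Our first result is the full Gaussian law, at a resolution much finer than the mean spacing $\pi/\log X$ of the zeros. Like all our theorems, it is unconditional.

\begin{theorem}\label{thm1}
Let $0<\delta=\delta(X)\le1$ satisfy $\log(1/\delta)=o(\sqrt{\log\log X})$. Then for either sign and any fixed $I$,
$$
\mathcal N^\pm\Big(\max_{|s-\frac12|\le\delta/\log X}|L(s,E_d)|;I\Big)=\mu(I)+o(1).
$$
Further, for any $\theta\in\mathbb C$ with $|\theta|=1$ there is a set $\mathcal S_X\subset[0,\delta]$ of measure $(1-o(1))\delta$ such that, uniformly for $t\in\mathcal S_X$,
$$
\mathcal N^\pm\Big(\Big|L\Big(\frac12+\frac{\theta t}{\log X},E_d\Big)\Big|;I\Big)=\mu(I)+o(1).
$$
\end{theorem}

Our second result gives lower bounds of the type in \cite{RS2}. They hold at the central point itself for odd twists, and for every small real shift for even twists.

\begin{theorem}\label{thm2}
There is a constant $c>0$, depending only on $E$, such that for any fixed $I$
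$$
\mathcal N^-\big(|L'(\tfrac12,E_d)|/\log X;I\big)\ge c\,\mu(I)+o(1).
$$
The same lower bound holds for $\mathcal N^+(|L(\frac12+t/\log X,E_d)|;I)$ whenever $t=t(X)>0$ tends to $0$ with $\log(1/t)=o(\sqrt{\log\log X})$.
\end{theorem}

The proof works separately for each sign of $d$ and each class modulo $\operatorname{lcm}(8,N)$. So if $L(\frac12,E)\ne0$, the Gross--Zagier formula \cite{GZ} shows that for a positive proportion of Heegner discriminants the Heegner point on $E$ has height $|d|^{1/2}(\log|d|)^{1/2+o(1)}$. If one grants the Birch--Swinnerton-Dyer formula in rank one, announced in \cite{O3}, then for every $E$ the regulator times the order of the Tate--Shafarevich group is $|d|^{1/2+o(1)}$ for a positive proportion of twists. This is the size suggested by Hindry's analogue of the Brauer--Siegel theorem \cite{Hi}.

Theorem \ref{thm1} comes from a factorization into primes and zeros, in the spirit of \cite{GHK}, with a bounded error. Put
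$$
\cP(d)=\sum_{p\le X^{1/10}}\frac{a(p)\chi_d(p)}{\sqrt p}.
$$

\begin{theorem}\label{thm3}
Given $\eta>0$ there is a $K$ such that, for large $X$, the following holds for all $d\in\cE^\pm(X)$ outside a proportion $\eta$. The function $L(s,E_d)$ has at most $K$ zeros $\rho$ with $|\rho-\frac12|\le2/\log X$, and for $|s-\frac12|\le1/\log X$
$$
\Big|\log|L(s,E_d)|-\cP(d)+\tfrac12\log\log X-\sum_{\rho}\log\big(|s-\rho|\log X\big)\Big|\le K,
$$
the sum being over these zeros, with multiplicity.
\end{theorem}

\begin{corollary}\label{cor}
The conjecture \eqref{KS} holds if and only if, for every $\varepsilon>0$, only $o(X)$ of the $d\in\cE^+(X)$ have a zero of $L(s,E_d)$ within $\exp(-\varepsilon\sqrt{\log\log X})/\log X$ of $\frac12$.
\end{corollary}

We stress that we do not prove \eqref{KS}. Nor do we remove GRH from the theorem of \cite{RS2} for even twists at $s=\frac12$ exactly.

The difficulty in this family lies with the terms $n\approx Xe^{-H}$ of the approximate functional equation for which $H$ is small, since their mean square admits a mollifier of length only $e^{cH}$. In $\Lambda(s,E_d)-\Lambda(\frac12,E_d)$ these terms carry the small weight $H/\log X$. We show that leaving the larger primes unmollified costs less than $(\log X/H)^{19/20}$, if the cost is measured by a moment of order $\frac35$. The remaining value $\Lambda(\frac12,E_d)$ vanishes for odd twists, and for even twists it is bounded through Waldspurger's theorem that $L(\frac12,E_d)\ge0$.

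The closest earlier work is the preprint \cite{O2}, which bounds the proportion of twists of large analytic rank. It compares derivatives of sufficiently high order with an Euler product, following a strategy of \cite{KMV}. The use of shorter mollifiers for longer pieces of the Dirichlet series appears there, as does the comparison with an average over all integers, and our lower bound \eqref{lower} is a variant of their result. What is needed here is control of all the Taylor coefficients, down to the first. For this we use a mean value estimate with no logarithmic loss, which we prove by the method of Li \cite{Li}, building on \cite{So,SY}. The mollifiers are truncated exponentials, as in \cite{RS1,Ha}.

\section{Notation and statements of the key propositions}

Put $N_0=\operatorname{lcm}(8,N)$ and $\cL=\log X$. As in \cite{RS1} we fix the sign of $d$ and its class modulo $N_0$. This determines the root number $\epsilon$ and the values $\chi_d(p)$ for $p\mid N_0$. It suffices to prove the theorems within each such class. Let $\bP$ and $\bE$ denote proportion and average over the $d$ in the class with $X<|d|\le2X$. Let $\bE_\Phi$ be the normalized average with weight $\Phi(|d|/X)$, where $\Phi\ge0$ is a fixed non-zero smooth function supported in $(1,2)$. Implied constants may depend on $E$ and on the fixed smooth functions.

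Let $\omega$ range over completely multiplicative functions with values in $\{0,\pm1\}$ which agree with $\chi_d$ at the primes dividing $N_0$. For $m\in\mathbb Z$ let $\omega_m$ be the one with $\omega_m(p)=(\frac mp)$ for $p\nmid N_0$. Thus $\omega_d=\chi_d$, and functions of $\omega$ may be regarded as functions of $d$. Fix an even Schwartz function $\Psi\ge0$ with $\Psi\ge1$ on $[-2,2]$ and $\widehat\Psi$ supported in $[-1,1]$, and set
$$
\bE^*f=\frac1{X\widehat\Psi(0)}\sum_{m\in\mathbb Z}\Psi\Big(\frac mX\Big)f(\omega_m).
$$
Then $\bE f\ll\bE^*f$ for $f\ge0$. We write $\EE$ for expectation when the $\omega(p)$ with $p\nmid N_0$ are independent, symmetric, and equal to $0$ with probability $1/p$. We write $\EE^\flat$ when this probability is $1/(p+1)$.

Fix a smooth $V$ supported in $[\frac12,2]$ with $\sum_{j\in\mathbb Z}V(x/2^j)=1$ for $x>0$. For a function $w$ on $\mathbb R$ put
$$
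D[w]=\sum_{n\ge1}\frac{a(n)\omega(n)}{\sqrt n}\,w\Big(\log\frac Xn\Big).
$$
The first proposition contains the arithmetic input.

\begin{proposition}\label{prop1}
{\rm(a)} Uniformly for $Y>0$ and real $t$,
$$
\bE\Big|\sum_n\frac{a(n)\chi_d(n)}{n^{1/2+it}}V\Big(\frac nY\Big)\Big|^2\ll(1+|t|)^{22}.
$$
{\rm(b)} For $n\le X$ we have $\bE^*\omega(n)=\EE\,\omega(n)$.

\noindent{\rm(c)} Let $H\ge0$, let $w$ vanish on $(-\infty,H]$, and suppose that $|w^{(j)}|\le1$ for $0\le j\le20$. If $\ell\le e^H$ is coprime to $N_0$, then
\begin{align*}
\bE^*\big(|D[w]|^2\omega(\ell)\big)&=\EE\big(|D[w]|^2\omega(\ell)\big)+O(\ell^2e^{-H}),\\
\bE_\Phi\big(D[w]\omega(\ell)\big)&=\EE^\flat\big(D[w]\omega(\ell)\big)+O_\varepsilon(\ell e^{-H/2}X^\varepsilon).
\end{align*}
\end{proposition}

Next we define the mollifiers. For $\re s\ge0$ let
$$
L_p(s)=\sum_{j\ge0}\frac{a(p^j)\omega(p)^j}{p^{j(1/2+s)}},\qquad L_0(s)=\prod_{p\mid N_0}L_p(s),\qquad L_0=L_0(0)>0.
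$$
For integers $r\ge0$ put
$$
H_r=e^{-r}\cL,\qquad y_r=e^{H_r},\qquad S_r(s)=\sum_{\substack{y_{r+1}<p\le y_r\\ p\nmid N_0}}\log L_p(s),\qquad e_r(x)=\sum_{j=0}^{2r^2}\frac{x^j}{j!}.
$$
Let $J=\lfloor\log\cL\rfloor$, so that $1\le H_J<e$ and $S_r=0$ for $r>J$. For $\sigma\ge0$ and integers $R$ define
$$
F_R(\sigma)=\prod_{r\ge R}e^{S_r(\sigma)},\qquad M_R(\sigma)=\prod_{r\ge R}e_r(-S_r(\sigma)),
$$
and let $\cG_R(\sigma)$ be the event that $|S_r(\sigma)|\le r^2/5$ for all $r\ge R$. We omit $\sigma$ when it is $0$. Throughout, $R_0$ and $A$ are sufficiently large constants.

Finally, let $R_1=\lceil\log\log\log X\rceil$ and
$$
\cQ=\frac1{\sqrt{\log\cL}}\sum_{p\le y_{R_1},\ p\nmid N_0}\frac{a(p)\omega(p)}{\sqrt p}.
$$
We write $\bP_I$ and $\bE_I$ for $\bP$ and $\bE$ conditioned on $\cQ\in I$. \emph{Implied constants never depend on $I$.}

\begin{proposition}\label{prop2}
Let $R'\ge R\ge R_0$ and $\sigma\ge0$.

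\noindent{\rm(a)} We have $M_R(\sigma)>0$, and $\frac12\le M_R(\sigma)F_R(\sigma)\le2$ on $\cG_R(\sigma)$.

\noindent{\rm(b)} We have
$$
\bP\big(\cG_R(\sigma)^c\big)\ll e^{-2R^2},\qquad \Big(\bE\,\one_{\cG_R}(F_{R'}/F_R)^{6/7}\Big)^{7/6}\ll e^{\frac{13}{14}(R'-R)}.
$$
If $\sigma=0$ and $X$ is large in terms of $R$, $R'$, $I$, the same bounds hold with $\bP_I$ and $\bE_I$.

\noindent{\rm(c)} We have $\bP(\cQ\in I)\to\mu(I)$, and $\cP(d)/\sqrt{\log\cL}-\cQ\to0$ in probability. For fixed $R$ and $W\ge2$,
$$
\bE\big|\log F_R-\cP(d)+\tfrac12\log\cL\big|^2\ll_R1,\qquad \bE\big|\log(F_R(W/\cL)/F_R)\big|^2\ll(\log W)^2.
$$
\end{proposition}

The last proposition collects the mollified moments. For smooth $\phi$ supported in $[\frac13,3]$, put $\|\phi\|=\max_{j\le A}\sup|\phi^{(j)}|$ and $D_v[\phi]=D[\phi(\cdot/H_v)]$. Fix a smooth $\psi$ equal to $1$ on $(-\infty,\frac1{10}]$ and to $0$ on $[\frac15,\infty)$, and put
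$$
\mathcal D_W=\sum_n\frac{a(n)\omega(n)}{n^{1/2+W/\cL}}\,\psi\Big(\frac{\log n}\cL\Big).
$$

\begin{proposition}\label{prop3}
{\rm(a)} If $0\le v\le J$ and $R\ge1.01v+R_0$, then
$$
\bE\big|D_v[\phi]M_R\big|^2\ll\|\phi\|^2(v+1)e^{R-v}.
$$
If $X$ is large in terms of $v$, $R$, $\phi$, $I$, then the same bound holds with $\bE_I$, and
$$
\bE_\Phi\big(\one_{\cQ\in I}D_v[\phi]M_R\big)=\mu(I)\big(L_0\phi(e^v)+O(\|\phi\|e^{v-R})\big).
$$
{\rm(b)} For $R\ge R_0$ we have $\bE\big(L(\frac12,E_d)M_R\big)\ll1$.

\noindent{\rm(c)} If $R\ge R_0$, $W$ is large in terms of $R$, and $X$ is large in terms of both, then
$$
\bE\big|\mathcal D_WM_R(W/\cL)-L_0\big|^2\ll e^{-2R^2}.
$$
\end{proposition}

\section{Deducing the Theorems from the main propositions}

We work with the rescaled function
$$
Z(z)=Q_d^{z/\cL}\,\Gamma(1+z/\cL)\,L(\tfrac12+z/\cL,E_d)=\epsilon Z(-z).
$$
For bounded $z$ we have $|Z(z)|\asymp|L(\frac12+z/\cL,E_d)|$. Let $\cW$ be the set of smooth $w$ such that, for $0\le j\le A+2$,
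$$
|w^{(j)}(h)|\le\frac{(1+h)^{1-j}}{\cL}\quad(0\le h\le3\cL),\qquad |w^{(j)}(h)|\le\frac{e^{2h}}\cL\quad(h\le0).
$$
Put $\Xi_0=\sup_{w\in\cW}|D[w]|$. For $u\ge1$ let $\Xi_u$ be the same supremum over those $w$ that vanish on $[H_u,\infty)$. Fix a smooth $\phi_0\ge0$ supported in $[\frac12,2]$ with $\sum_{v\in\mathbb Z}\phi_0(e^vx)=1$ for $x>0$. Note that $\phi_0(1)=1$.

\begin{lemma}\label{lem1}
For $|z|\le B$ we have $Z(z)-Z(0)\ll_B\Xi_0$. For fixed $W\ge2$ and large $X$,
\begin{equation}\label{ZW}
Z(W)=Z(0)+(1+o(1))e^W\mathcal D_W+O(e^{0.95W}\Xi_0).
\end{equation}
If $k\in\{1,2\}$, $(-1)^k=\epsilon$, and $u\ge1$ is fixed, then
\begin{equation}\label{Zk}
Z^{(k)}(0)=2\sum_{v=0}^ue^{-kv}D_v[x^k\phi_0(x)]+O(\Xi_u)+O_u(\Xi_0/\cL).
\end{equation}
\end{lemma}

\begin{proof}
Put $g(x)=\exp(x-e^x)$, $s=z/\cL$, and $c_d=\log(Q_d/X)=O(1)$. Then $Z(z)=\int_{\mathbb R}\vartheta(x)e^{sx}dx$, where
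$$
\vartheta(x)=\sum_n\frac{a(n)\chi_d(n)}{\sqrt n}\,g\big(x+\log(n/Q_d)\big).
$$
The functional equation says that $\vartheta(-x)=\epsilon\vartheta(x)$. Hence $Z(z)-Z(0)=D[w_z]$ with
$$
w_z(h)=\int_0^\infty g(x-h-c_d)\big(e^{sx}+\epsilon e^{-sx}-1-\epsilon\big)dx.
$$
For $h\le0$, each derivative of $w_z$ is $O(|s|e^{2h})$. For $h\ge0$ we extend the integral to $\mathbb R$ and find
\begin{equation}\label{wz}
w_z(h)=\Gamma(1+s)e^{s(h+c_d)}+\epsilon\Gamma(1-s)e^{-s(h+c_d)}-1-\epsilon+O(|s|e^{-h/2}),
\end{equation}
where the derivatives of the error term obey the same bound. Thus $w_z\in O_B(1)\cW$ for $|z|\le B$, which is the first claim.

Take $z=W$, and subtract $\Gamma(1+s)e^{s(h+c_d)}\psi(1-h/\cL)$ from $w_z$. The subtracted function contributes $\Gamma(1+s)Q_d^s\mathcal D_W$. What is left of the first term in \eqref{wz} vanishes for $h\ge0.9\cL$, so the difference lies in $O(W^{A+2}e^{0.9W})\cW$. This gives \eqref{ZW}.

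By Cauchy's formula $Z^{(k)}(0)=D[w]$, where $w=\partial_z^kw_z|_{z=0}\in O(1)\cW$. Let $\chi(h)=\sum_{v\le u}\phi_0(e^vh/\cL)$, which is $0$ for $h\le H_u/2$ and $1$ for $h\ge H_u$. Then $D[w(1-\chi)]\ll\Xi_u$. By \eqref{wz}, $(w(h)-2(h/\cL)^k)\chi(h)$ lies in $O_u(1/\cL)\cW$. Finally $D[2(h/\cL)^k\chi(h)]$ is the sum in \eqref{Zk}, since the terms with $v<0$ are supported on $h>\cL$.
\end{proof}

The next lemma is the heart of the argument.

\begin{lemma}\label{lem2}
Let $u\ge0$ and $R\ge1.01u+R_0$. If $X$ is large in terms of $u$, $R$, $I$, then
$$
\Big(\bE_I\,\one_{\cG_R}(\Xi_u/F_R)^{3/5}\Big)^{5/3}\ll(u+1)^{1/2}e^{(R-3u)/2}.
$$
The same holds with $\bE$ in place of $\bE_I$.
\end{lemma}

\begin{proof}
Let $w$ be one of the functions in the definition of $\Xi_u$. On $h\le\cL$ it is the sum of the functions $w(h)\phi_0(h/H_v)$ for $u\le v\le J$, and of a remainder supported on $h\le e$. The $v$-th function equals $e^{-v}\phi(h/H_v)$, where $\phi$ is supported in $[\frac12,2]$ and has $A+2$ bounded derivatives.

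Fix a smooth $\phi_*$ supported in $[\frac13,3]$ and equal to $1$ on $[\frac12,2]$, and put $\varphi_j(x)=\phi_*(x)e^{2\pi ijx/3}$. Expanding $\phi$ in a Fourier series gives
\begin{equation}\label{Xi}
\Xi_u\ll\sum_{v=u}^J\sum_{j\in\mathbb Z}\frac{e^{-v}|D_v[\varphi_j]|}{(1+|j|)^{A+2}}+\frac{\Xi_*}{\cL}.
\end{equation}
Here the last term bounds the remainder. By a dyadic decomposition and Mellin inversion we may take
$$
\Xi_*=\sum_{j\ge-6}4^{-j}\int_{\mathbb R}\Big|\sum_n\frac{a(n)\chi_d(n)}{n^{1/2+it}}V\Big(\frac n{2^jX}\Big)\Big|\frac{dt}{(1+|t|)^{20}},
$$
and $\bE\,\Xi_*^2\ll1$ by Proposition \ref{prop1}(a).

For the $v$-th term put $R'=R+\lceil1.01(v-u)\rceil$. On $\cG_R$ we have $1/F_R\le2M_{R'}F_{R'}/F_R$. Since $\frac53=\frac12+\frac76$, H\"older's inequality and Propositions \ref{prop3}(a) and \ref{prop2}(b) give
\begin{align*}
\Big(\bE\,\one_{\cG_R}\Big(\frac{e^{-v}|D_v[\varphi_j]|}{F_R}\Big)^{3/5}\Big)^{5/3}
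&\ll(1+|j|)^Ae^{-v}(v+1)^{1/2}e^{\frac12(R'-v)+\frac{13}{14}(R'-R)}\\
&\ll(1+|j|)^A(v+1)^{1/2}e^{(R-3u)/2}e^{-(v-u)/20}.
\end{align*}
In the same way, taking $R'=J+1$ so that $F_{R'}=1$, the corresponding quantity for $\Xi_*/\cL$ is $O(\cL^{-1/14})$. Now raise \eqref{Xi} to the power $\frac35$, use subadditivity, and sum over $v$ and $j$. This proves the claim for $\bE$.

For each fixed $v$ and $j$ the displayed bound also holds with $\bE_I$ once $X$ is large. The series just summed converges uniformly in $X$, and $\bE_If\le2\mu(I)^{-1}\bE f$ for $f\ge0$ and large $X$. So the terms outside a finite set, depending on $u$, $R$ and $I$, make an acceptable contribution. The claim for $\bE_I$ follows.
\end{proof}

For any fixed $R\ge R_0$, we deduce that
\begin{equation}\label{tight}
\Xi_0/F_R\ \text{ and }\ Z(0)/F_R\ \text{ are bounded in probability as }X\to\infty.
\end{equation}
Indeed, by Proposition \ref{prop2}(c) this assertion does not depend on $R$, and we may take $R$ so large that $\bP(\cG_R^c)$ is as small as we please. On $\cG_R$ we use Lemma \ref{lem2} with $u=0$, and Proposition \ref{prop3}(b) together with $Z(0)\ge0$.

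\begin{proof}[Proof of Theorem \ref{thm3}]
Choose $R$ large in terms of $\eta$, and let $W$ be large in terms of $R$. By \eqref{tight} and Propositions \ref{prop2} and \ref{prop3}(c), there is a $K_1$ independent of $W$ such that the following all hold for large $X$, outside a proportion $\eta$ of the $d$:
$$
\Xi_0+Z(0)\le K_1F_R,\qquad \big|\log F_R-\cP(d)+\tfrac12\log\cL\big|\le K_1,
$$
$$
\mathcal D_W\ge\tfrac14L_0F_R(W/\cL)\ge W^{-K_1}F_R.
$$
If $W$ is large enough in terms of $K_1$, then \eqref{ZW} gives for these $d$
\begin{equation}\label{lower}
|Z(W)|\ge F_R.
\end{equation}
Fix such a $W\ge4$. By Lemma \ref{lem1}, $f=Z/F_R$ satisfies $|f|\le K_2$ on $|z|<2W$, with $K_2$ depending only on $\eta$ and $E$.

The holomorphic functions on this disc with $|f|\le K_2$ and $|f(W)|\ge1$ form a compact family that does not contain $0$. By Hurwitz's theorem their zeros $z_\rho$ in $|z|\le2$ are bounded in number. The quotients $f(z)/\prod(z-z_\rho)$ are uniformly bounded by the maximum principle, are bounded below at $W$, and do not vanish in $|z|\le2$. By compactness and Hurwitz's theorem again, they are uniformly bounded below on $|z|\le1$. This is the theorem.
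\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Corollary \ref{cor}]
For $|z_\rho|\le2$ we have
$$
\frac1\delta\int_0^\delta\big|\log|\theta t-z_\rho|\big|\,dt\ll1+\log(1/\delta)=o(\sqrt{\log\cL}).
$$
Choose $t$ uniformly in $[0,\delta]$, independently of $d$. Since $\eta$ is arbitrary in Theorem \ref{thm3},
$$
\frac{\log|L(\frac12+\theta t/\cL,E_d)|+\frac12\log\cL}{\sqrt{\log\cL}}-\cQ
$$
tends to $0$ in probability. Fubini's theorem provides the set $\mathcal S_X$, and $\cQ$ is asymptotically Gaussian. The maximum over the disc is at least the value at any one $t\in\mathcal S_X$, and Theorem \ref{thm3} bounds it above by $O_\eta(e^{\cP(d)}\cL^{-1/2})$ outside a proportion $\eta$. This proves Theorem \ref{thm1}.

Let $\lambda_d=\log^+(1/(\cL|\rho-\frac12|))/\sqrt{\log\cL}\in[0,\infty]$, where $\rho$ is the zero nearest to $\frac12$. Theorem \ref{thm3} at $s=\frac12$ shows that, outside a proportion $\eta+o(1)$, the quantity $\cQ'=(\log L(\frac12,E_d)+\frac12\log\cL)/\sqrt{\log\cL}$ satisfies
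$$
\cQ-K\lambda_d-o(1)\le\cQ'\le\cQ-\lambda_d+o(1).
$$
So if $\lambda_d\to0$ in probability, then \eqref{KS} holds. Conversely, \eqref{KS} implies that $\bE(\arctan\cQ-\arctan\cQ')\to0$. The second inequality then forces $\lambda_d\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $k\in\{1,2\}$ satisfy $(-1)^k=\epsilon$. Let $u$ be a large constant, independent of $I$, and put $R=\lceil1.01u+R_0\rceil$. Set
$$
\cY=2M_R\sum_{v=0}^ue^{-kv}D_v[x^k\phi_0(x)],\qquad \mathcal T=\one_{\cG_R}\Xi_u/F_R.
$$
Proposition \ref{prop3}(a) gives $\bE_\Phi(\one_{\cQ\in I}\cY)=\mu(I)(2L_0+O(ue^{-R}))$. Using also the second moment bound there and Lemma \ref{lem2}, we have for large $X$
$$
\bE_I\max(\cY,0)\ge c_1,\qquad \bE_I\cY^2\ll e^R,\qquad (\bE_I\mathcal T^{3/5})^{5/3}\ll e^{-0.99u},
$$
with $c_1>0$ independent of $u$ and $I$.

Let $\mathcal A$ be the event $Z^{(k)}(0)\ge c_1F_R/8$. By \eqref{Zk} and \eqref{tight}, apart from a proportion $o(1)$ of the $d$, we have $\cY\le c_1/2+O(\mathcal T)$ on $\cG_R\setminus\mathcal A$. Hence
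$$
c_1\ll\bE_I\min(|\cY|,\mathcal T)+e^{R/2}\big(\bP_I(\mathcal A)+e^{-2R^2}\big)^{1/2}.
$$
By H\"older's inequality,
$$
\bE_I\min(|\cY|,\mathcal T)\le\bE_I\big(|\cY|^{4/7}\mathcal T^{3/7}\big)\le(\bE_I\cY^2)^{2/7}(\bE_I\mathcal T^{3/5})^{5/7}\ll e^{-u/8}.
$$
Fixing $u$ large enough, we conclude that $\bP_I(\mathcal A)\ge c$ for large $X$, with $c>0$ independent of $I$.

On $\mathcal A$ we have $F_R\ll Z^{(k)}(0)\ll\Xi_0$. When $k=1$, $Z'(0)=L'(\frac12,E_d)/\cL$. So by \eqref{tight} and Proposition \ref{prop2}(c), for all but $o(X)$ of the $d\in\mathcal A$,
$$
\log\big(L'(\tfrac12,E_d)/\cL\big)+\tfrac12\log\cL=(\cQ+o(1))\sqrt{\log\cL}.
$$
This proves the first assertion.

When $k=2$, Lemma \ref{lem1} gives $Z(t)=Z(0)+\frac12t^2Z''(0)+O(t^4\Xi_0)$. Since $Z(0)\ge0$ and $t\to0$, all but $o(X)$ of the $d\in\mathcal A$ satisfy $t^2F_R\ll Z(t)\ll Z(0)+\Xi_0$. The second assertion follows in the same way.
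\end{proof}

\section{Proof of Proposition \ref{prop1}}

For odd $n$, Poisson summation (see \cite[Lemma 2.6]{So} or \cite[Lemma 2.3]{Li}) gives
\begin{equation}\label{Poisson}
\sum_m\Big(\frac mn\Big)\Psi\Big(\frac mU\Big)=\frac Un\sum_{k\in\mathbb Z}G_k(n)\widehat\Psi\Big(\frac{kU}n\Big).
\end{equation}
We use the following facts from \cite[Lemma 2.3]{So}. The Gauss sum $G_k(n)$ is multiplicative in $n$, and $|G_k(n)|\le n$. The value $G_0(n)$ is Euler's function if $n$ is a square, and $0$ otherwise. If $p^\alpha\|k$, then $G_k(p^\beta)=0$ for $\beta\ge\alpha+2$. If $p\nmid k$, then $G_k(p)=(\frac kp)\sqrt p$. If $p\|k$, then $G_k(p)=0$ and $G_k(p^2)=-p$. Part (b) is immediate from \eqref{Poisson} and the support of $\widehat\Psi$.

Put
$$
B_\omega(Y,t)=\sum_{(n,N_0)=1}\frac{a(n)\omega(n)}{n^{1/2+it}}V\Big(\frac nY\Big),\qquad B_m=B_{\omega_m}.
$$
For square-free $m$, let $B_m^*$ be the analogous sum over all $n$, formed with the coefficients of the $L$-function of the twist $E_m$ of $E$ by $\mathbb Q(\sqrt m)$. This twist has conductor $\asymp m^2$. The two Euler products differ only at primes dividing $N_0$, so
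\begin{equation}\label{BB}
|B_m(Y,t)|\le\sum_{r\mid N_0^\infty}\frac{d(r)}{\sqrt r}|B_m^*(Y/r,t)|,
\end{equation}
and the same holds with $B_m$ and $B_m^*$ interchanged. Write $T=1+|t|$, let $\sum^\flat$ denote a sum over square-free integers, and define
$$
\Delta(K)=\sup_{1\le K'\le K}\ \sup_{Y,t}\ \frac1{K'T^{22}}\sideset{}{^\flat}\sum_{|m|\le K'}|B_m(Y,t)|^2,
$$
with $\Delta(K)=0$ for $K<1$. The convexity bound gives $\Delta(K)\ll K^2$.

\begin{lemma}\label{lem3}
Let $(\ell,N_0)=1$, $K=4\ell Y_1Y_2/U$, and $T_i=1+|t_i|$. Then
\begin{multline*}
\sum_m\Psi\Big(\frac mU\Big)B_m(Y_1,t_1)B_m(Y_2,t_2)\Big(\frac m\ell\Big)\\
=U\widehat\Psi(0)\,\EE\big(B_\omega(Y_1,t_1)B_\omega(Y_2,t_2)\omega(\ell)\big)+O\big(\Delta(K)\ell^2\sqrt{Y_1Y_2}\,(T_1T_2)^{13}\big).
\end{multline*}
\end{lemma}

\begin{proof}
Apply \eqref{Poisson}. The term $k=0$ is the main term. The others contribute
\begin{equation}\label{dual}
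\frac U{\sqrt{Y_1Y_2}}\sum_{0<|k|\le K}\ \sum_{(n_1n_2,N_0)=1}\frac{a(n_1)a(n_2)}{n_1^{it_1}n_2^{it_2}}\frac{G_k(n_1n_2\ell)}{n_1n_2\ell}\,\Omega_k\Big(\frac{n_1}{Y_1},\frac{n_2}{Y_2}\Big),
\end{equation}
where
$$
\Omega_k(x_1,x_2)=\frac{V(x_1)V(x_2)}{\sqrt{x_1x_2}}\,\widehat\Psi\Big(\frac{4k}{Kx_1x_2}\Big)
$$
has all its derivatives bounded uniformly in $k$.

Write $k=k_1k_2^2$ with $k_1$ square-free. Let $\mathcal Z_k(s_1,s_2)$ be the formal Dirichlet series obtained from the inner sum by deleting $\Omega_k$ and replacing $it_j$ by $s_j$. Put $L_{k_1}(s)=\sum_{(n,N_0)=1}a(n)(\frac{k_1}n)n^{-1/2-s}$ and
$$
\Pi_1(s)=\prod_{p\nmid3N_0}\Big(1-\frac{a(p)^2}{p^{1+s}}\Big),\qquad \Pi_2(s)=\prod_{p\nmid3N_0}\Big(1-\frac{a(p^2)}{p^{1+s}}\Big).
$$
Define coefficients $C_k$ by
$$
\mathcal Z_k=L_{k_1}(s_1)L_{k_1}(s_2)\Pi_1(s_1+s_2)\Pi_2(2s_1)\Pi_2(2s_2)\sum_{q_1,q_2}\frac{C_k(q_1,q_2)}{q_1^{s_1}q_2^{s_2}}.
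$$
Write $x_j=p^{-s_j}$, and suppose that $p\nmid3N_0\ell k_2$. The Euler factor of $\mathcal Z_k$ at $p$ is
$$
1+\frac{a(p)}{\sqrt p}\Big(\frac{k_1}p\Big)(x_1+x_2)\quad\text{or}\quad 1-\frac{a(p)^2x_1x_2+a(p^2)(x_1^2+x_2^2)}p,
$$
according as $p\nmid k_1$ or $p\mid k_1$. Dividing the first of these by the Euler factors of $L_{k_1}(s_1)L_{k_1}(s_2)$ yields the second, up to terms with coefficients $O(p^{-3/2})$. So in both cases the Euler factor of $C_k$ is $1$ plus a series whose coefficients have absolute sum $O(p^{-3/2})$. At each remaining prime $p\nmid N_0$, with $p^\alpha\|k_2$, its coefficients have absolute sum $O((\alpha+1)^4)$. Taking the maximum over the boundedly many local possibilities for $k_1$, we obtain a majorant $C^*$ of $|C_k|$ which is independent of $k_1$ and satisfies $\sum C^*(q_1,q_2)\ll(k_2\ell)^{1/2}$.

Write $\Pi_j(s)=\sum b_j(r)r^{-1-s}$. The classical zero-free regions for $\zeta(s)$ and $L(s,\sym^2E)$ (see \cite[Chapter 5]{IK}) give $\sum_{r\le x}b_j(r)\ll x(\log2x)^{-2}$. Hence, for $\nu\ge0$,
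\begin{equation}\label{Pi}
\sum_r\frac{b_j(r)}{r^{1+i\tau}}V\Big(\frac r{2^\nu}\Big)\ll\frac{1+|\tau|}{(\nu+1)^2}.
\end{equation}

In \eqref{dual} write $n_j=n_j'rr_j^2q_j$ according to the factorization of $\mathcal Z_k$. Insert the dyadic partition of unity in the five variables $n_1',n_2',r,r_1,r_2$. Given $q_1,q_2$ and the dyadic sizes of $r,r_1,r_2$, only $O(1)$ dyadic sizes $Y_1',Y_2'$ of $n_1',n_2'$ are compatible with $n_j\asymp Y_j$. Now apply Mellin inversion to $\Omega_k$ on the imaginary axes, where its transform is $O((1+|\tau_1|+|\tau_2|)^{-100})$. This separates the five variables.

By \eqref{Pi}, the sums over $r,r_1,r_2$ contribute $O((T_1T_2)^2(1+|\tau_1|+|\tau_2|)^3)$ in total over all dyadic sizes. By Cauchy's inequality,
$$
\sideset{}{^\flat}\sum_{|k_1|\le K/k_2^2}\ \prod_{j=1}^2|B_{k_1}(Y_j',t_j+\tau_j)|\le\Delta(K)\frac K{k_2^2}\prod_{j=1}^2(1+|t_j+\tau_j|)^{11}.
$$
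Integrating, and summing over $q_1$, $q_2$ and $k_2$, we find that \eqref{dual} is
$$
\ll\frac U{\sqrt{Y_1Y_2}}\,\Delta(K)K\ell^{1/2}(T_1T_2)^{13},
$$
which proves the lemma.
\end{proof}

The next lemma is Li's estimate \cite[Proposition 3.2]{Li}, which is stated there for forms of level one.

\begin{lemma}\label{lem4}
We have $\Delta(K)\ll1$.
\end{lemma}

\begin{proof}
We first note that $\EE|B_\omega(Y,t)|^2\ll T$. We may assume $Y\ge\frac12$. The relevant double Dirichlet series $\prod_{p\nmid N_0}\EE(L_p(s_1)L_p(s_2))$ equals
$$
\zeta(1+s_1+s_2)L(1+s_1+s_2,\sym^2E)L(1+2s_1,\sym^2E)L(1+2s_2,\sym^2E)
$$
times a function that is holomorphic and bounded for $\re s_j\ge-\frac15$. Apply Mellin inversion with $\re s_1=\frac1{10}$, move $s_2$ to the line $\re s_2=-\frac15$ across the simple pole at $-s_1$, and use the convexity bound.

Let $P$ be large and let $p\in(P,2P]$ be prime. Removing the Euler factor at $p$ gives
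$$
B_m(Y,t)=B_{mp^2}(Y,t)+\frac{a(p)}{p^{1/2+it}}\Big(\frac mp\Big)B_m\Big(\frac Yp,t\Big)-\frac1{p^{1+2it}}\Big(\frac mp\Big)^2B_m\Big(\frac Y{p^2},t\Big).
$$
The integers $mp^2$ with $m$ square-free are distinct. Averaging over $p$, and using Lemma \ref{lem3} with $U=4KP^2$ and $\ell=1$, we obtain
$$
\sideset{}{^\flat}\sum_{|m|\le K}|B_m(Y,t)|^2\ll\frac{\log P}P\Big(KP^2T+\Delta\Big(\frac{Y^2}{KP^2}\Big)YT^{26}\Big)+\frac{\Delta(K)KT^{22}}P.
$$
Let $K_0\ge1$, and put $\Delta^*=\sup_K\Delta(K)(1+K/K_0)^{-2}$, which is finite. Take $P=P_1^2T^{10}$ with $P_1$ large, and write
$$
\mathcal B(K)=K(1+K/K_0)^2(P_1^4+\Delta^*/P_1).
$$
Since $(\log P)/P\le P_1^{-1}T^{-5}$, the last estimate and \eqref{BB} give
\begin{equation}\label{short}
\sideset{}{^\flat}\sum_{|m|\le K}|B^*_m(Y,t)|^2\ll\mathcal B(K)\,T^{22}\Big(1+\frac Y{KT}\Big)^5.
\end{equation}
Here and below the implied constants are independent of $P_1$ and $K_0$.

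To remove the last factor, suppose that $K/2<|m|\le K$ and $Y>KT$. Write $B_m^*(Y,t)$ as a Mellin integral of $L(\frac12+it+s,E_m)$, move to $\re s=-5$, and apply the functional equation. Split the dual series into dyadic pieces of length $Y'$, and put $\varrho=YY'/(KT)^2$. For the pieces with $\varrho\le1$, move the line to $\re s=\frac14$. Stirling's formula, and one more Mellin inversion to remove the factor $(n/Y')^{\re s}$, give
$$
|B_m^*(Y,t)|\ll\sum_{Y'=2^\nu}\min(\varrho^{1/4},\varrho^{-5})\int_{\mathbb R}\frac{|B_m^*(Y',\tau-t)|}{(1+|\tau|)^{50}}\,d\tau.
$$
Since $Y'/(KT)\le\varrho$, Minkowski's inequality and \eqref{short} show that the sum of $|B_m^*(Y,t)|^2$ over these $m$ is $\ll\mathcal B(K)T^{22}$. By \eqref{short} this also holds when $Y\le KT$.

Summing over dyadic ranges of $m$ and using \eqref{BB}, we get $\Delta^*\ll P_1^4+\Delta^*/P_1$. Choosing $P_1$ to be a large constant gives $\Delta^*\ll1$, and we let $K_0\to\infty$.
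\end{proof}

Part (a) follows from Lemma \ref{lem4} and \eqref{BB}. For the first formula in (c), extract from $n$ its largest divisor $r\mid N_0^\infty$, and use a dyadic partition and Mellin inversion. This expresses $D[w]$ in terms of the $B_\omega(Y,t)$ with dyadic $Y\le2Xe^{-H}$, with weights $O(d(r)r^{-1/2}T^{-20})$ that do not depend on $\omega$. Lemmas \ref{lem3} and \ref{lem4} give the formula, since $\sum\sqrt{Y_1Y_2}\ll Xe^{-H}$.

The second formula in (c) follows on taking $Y=\ell Xe^{-H}\le X$ in the bound
\begin{equation}\label{first}
\sum_{n\le Y}\frac{|\bE_\Phi\chi_d(n)-\EE^\flat\omega(n)|}{\sqrt n}\ll X^\varepsilon\Big(\frac YX\Big)^{1/2}.
\end{equation}
To prove this we may assume that $(n,N_0)=1$. For square $n$, a count of square-free integers shows that the difference is $O(X^{-1/2+\varepsilon})$.

For non-square $n\in(Y',2Y']$, detect square-freeness by M\"obius inversion, writing $d=\alpha^2m$. Then $m$ runs smoothly over a progression modulo $N_0$ with $|m|\asymp M=X/\alpha^2$, on which $(\frac mn)$ has mean zero. The sum over $m$ is therefore negligible unless $M\le Y'X^\varepsilon$. In that range we use Heath-Brown's bound \cite[Corollary 4]{HB}: for coefficients of modulus at most $1$,
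$$
\sum_{m\le M}\ \sum_{n\le Y',\ n\text{ odd}}b_mc_n\Big(\frac mn\Big)\ll(MY')^\varepsilon\big(MY'^{1/2}+M^{1/2}Y'\big).
$$
Summing over $\alpha\le\sqrt{2X}$ gives $\sum_n|\bE_\Phi\chi_d(n)|\ll Y'X^{-1/2+\varepsilon}$, and \eqref{first} follows.

\section{Proof of Proposition \ref{prop2}}

Rankin--Selberg theory (see \cite[Lemma 3]{RS1}) gives, for a constant $c_E$,
\begin{equation}\label{PNT}
\sum_{p\le y}\frac{a(p)^2}p=\log\log y+c_E+O((\log y)^{-2}).
\end{equation}
For $p\nmid N_0$ we have $a(p^2)=a(p)^2-1$ and
\begin{equation}\label{logLp}
\log L_p(s)=\frac{a(p)\omega(p)}{p^{1/2+s}}+\frac{(a(p)^2-2)\omega(p)^2}{2p^{1+2s}}+O(p^{-3/2}).
\end{equation}
The primes occurring in $S_r$ satisfy $\sum1/p\ll1$. By independence it follows that, for each fixed $\lambda$,
\begin{equation}\label{expmom}
\EE\,e^{\lambda|S_r(s)|}\ll_\lambda1.
\end{equation}
This uses only that the $\omega(p)$ are independent with means $O(p^{-1/2})$. From $|x|^n/n!\le e^{e|x|-n}$ we also get
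\begin{equation}\label{er}
|e_r(x)e^{-x}-1|\le e^{5|x|-2r^2}.
\end{equation}
A Taylor polynomial of $e^x$ of even degree is positive on $\mathbb R$. With \eqref{er}, this proves (a).

As $\omega(p)\in\{0,\pm1\}$, each $\log L_p(\sigma)$ is a linear combination of $\omega(p)$ and $\omega(p^2)$ with bounded coefficients. Say that a polynomial $\sum c_\ell\omega(\ell)$ has \emph{size at most $B$} if it is supported on $\ell\le B$ and $\sum|c_\ell|\ell^2\le B$. Sizes are submultiplicative. So $e_r(-S_r(\sigma))$ has size at most $y_r^{O(r^2)}$, and $M_R(\sigma)$ has size at most $\exp(O(R^2e^{-R}\cL))$. As $R_0$ is large,
\begin{equation}\label{size}
M_R(\sigma)\text{ has size at most }e^{H_v/20}\text{ whenever }v\ge0\text{ and }R\ge1.01v+R_0.
\end{equation}
Likewise all the polynomials averaged in the rest of this section are supported on $\ell\le X^{1/2}$, and fixed powers of $\cQ$ have size $X^{o(1)}$. Proposition \ref{prop1}(b) therefore applies to them and to their products with powers of $\cQ$.

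By \eqref{PNT} the moments of $\cQ$ under $\EE$ and $\EE^\flat$ tend to those of $\mu$. By \eqref{first} the same is true under $\bE_\Phi$, for any choice of $\Phi$. Thus $\bP(\cQ\in I)\to\mu(I)$. The other claims in (c) are mean square computations under $\EE$. The mean square of $\cP(d)-\cQ\sqrt{\log\cL}$ is $O(R_1)$. The bound involving $\log F_R-\cP(d)$ follows from \eqref{PNT} and \eqref{logLp}. For the last bound, the expansion of $\log L_p$ and independence give, for $\re s,\re s'\ge0$,
\begin{equation}\label{diff}
\big(\EE|S_r(s)-S_r(s')|^8\big)^{1/8}\ll\min(1,|s-s'|H_r),
\end{equation}
and $\sum_r\min(1,We^{-r})\ll\log W$.

For (b), the indicator function of $|S_r(\sigma)|>r^2/5$ is at most $(5S_r(\sigma)/r^2)^{2r^2}$. By \eqref{expmom} with $\lambda=30$ this has expectation $O(3^{-2r^2})$, and we sum over $r\ge R$. Next, by \eqref{er},
$$
\one_{\cG_R}(F_{R'}/F_R)^{6/7}\ll\prod_{R\le r<R'}e_r(-\tfrac67S_r).
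$$
By \eqref{PNT}--\eqref{er} the expectation of the right side is
$$
\ll\prod_{\substack{y_{R'}<p\le y_R\\ p\nmid N_0}}\EE\,L_p(0)^{-6/7}\ll\exp\Big(\sum_{y_{R'}<p\le y_R}\frac{\frac{36}{49}a(p)^2-\frac67(a(p)^2-2)}{2p}\Big)\ll e^{\frac{39}{49}(R'-R)}.
$$
Since $\frac76\cdot\frac{39}{49}=\frac{13}{14}$, this proves (b) for $\bP$ and $\bE$. To condition on $\cQ$ we use the following observation.

\begin{lemma}\label{lem5}
Let $f\ge0$ be a function of $\omega$, depending on $X$, such that $\bE^*(f\cQ^j)=\EE(f\cQ^j)+o(1)$ for each fixed $j\ge0$. Suppose that $\EE|f-f'|^2=o(1)$, where $f'$ depends only on the primes $p>y_{R_1}$ and $\EE|f'|^2$ stays bounded. Then $\bE_If\ll\EE f+o(1)$.
\end{lemma}

\begin{proof}
Since $f'$ and $\cQ$ are independent, $\bE^*(f\cQ^j)=\EE f\cdot\int x^jd\mu+o(1)$. The method of moments, applied along subsequences on which $\EE f$ converges, gives $\bE^*(f\one_{\cQ\in I})=\mu(I)\EE f+o(1)$. Now divide by $\bP(\cQ\in I)$.
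\end{proof}

For fixed $r$, $R$, $R'$, the lemma applies to the two majorants above, with $f'=f$. The values of $r$ that are large in terms of $R$ and $I$ are handled by the unconditioned bound. This completes the proof.

\section{Proof of Proposition \ref{prop3}}

In this section $\|\cdot\|_q$ is the $L^q$ norm under $\EE$; the estimates for it hold equally under $\EE^\flat$. For $\re s>0$ the random series $L(s,\omega)=\sum a(n)\omega(n)n^{-1/2-s}$ converges in $L^4$, uniformly on vertical lines. We have a factorization into independent terms,
\begin{equation}\label{factor}
L(s,\omega)M_R(\sigma)=L_0(s)\,L_>(s)\prod_{r\ge R}\Theta_r(s),
\end{equation}
where
$$
L_>(s)=\prod_{p>y_R,\ p\nmid N_0}L_p(s),\qquad \Theta_r(s)=e^{S_r(s)}e_r(-S_r(\sigma)).
$$
By \eqref{expmom}, \eqref{er} and \eqref{diff}, $\|\Theta_r(s)-1\|_4\ll\min(1,|s-\sigma|H_r)+e^{-2r^2}$. Independence then gives, for an absolute constant $C$,
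\begin{equation}\label{Theta}
\Big\|\prod_{r\ge R}\Theta_r(s)-1\Big\|_4\le\prod_{r\ge R}\big(1+\|\Theta_r(s)-1\|_4\big)-1\ll\xi(1+\xi)^C,
\end{equation}
where $\xi=|s-\sigma|H_R+e^{-2R^2}$.

We turn to $L_>$. For $\re s\ge1/\cL$ we have $\|L_>(s)\|_4\ll_R1$. For an estimate uniform in $R$, note that for $p\nmid N_0$
$$
\EE\big(L_p(s_1)L_p(s_2)\big)=1+\frac{1+a(p^2)}{p^{1+s_1+s_2}}+\frac{a(p^2)}{p^{1+2s_1}}+\frac{a(p^2)}{p^{1+2s_2}}+O(p^{-2}).
$$
Treat the primes $p\le e^{1+|s|}$ trivially, and the rest by partial summation from \eqref{PNT} and the prime number theorem. This gives, for $\re s>0$,
$$
\sum_{p>y_R}\frac{a(p^2)}{p^{1+s}}\ll\log(2+|s|),\qquad \re\sum_{p>y_R}\frac1{p^{1+s}}\le\log\Big(1+\frac1{|s|H_R}\Big)+O(\log(2+|s|)).
$$
Hence, after enlarging $C$ in terms of $E$,
\begin{equation}\label{large}
\EE\big(L_>(s_1)L_>(s_2)\big)\ll(2+|s_1|+|s_2|)^C\Big(1+\frac1{|s_1+s_2|H_R}\Big).
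\end{equation}
The same partial summation shows that $\EE L_>(s)\to1$ if $R$ is fixed, $X\to\infty$, and $s\to0$ with $\re s>0$.

\medskip
\noindent\emph{Part (a).} We may assume $\|\phi\|\le1$. Write $\phi(x)\exp(-e^{-v}x)=\int\kappa(t)e^{itx}dt$, so that $\kappa(t)\ll(1+|t|)^{-A}$. Put $s_t=1/\cL+it/H_v$. Then $|X^{s_t}|=e$ and
\begin{equation}\label{Dv}
D_v[\phi]=\int_{\mathbb R}\kappa(t)X^{s_t}L(s_t,\omega)\,dt,\qquad \int_{\mathbb R}\kappa(t)X^{s_t}dt=\phi(e^v).
\end{equation}
We have $|s_t|\le1+|t|$, and for $s=s_t$, $\sigma=0$ we have $\xi\ll(1+|t|)e^{v-R}$. Put $\cY=D_v[\phi]M_R$. As $A$ is large, \eqref{factor}--\eqref{Dv} give
$$
\EE|\cY|^2\ll\iint\Big(1+\frac{e^{R-v}}{e^{-v}+|t_1-t_2|}\Big)\frac{dt_1\,dt_2}{(1+|t_1|)^2(1+|t_2|)^2}\ll(v+1)e^{R-v}.
$$
By \eqref{size} and Proposition \ref{prop1}(c) with $H=H_v/3$, we have $\bE^*|\cY|^2=\EE|\cY|^2+O(e^{-H_v/5})$. This proves the first bound.

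Now fix $v$, $R$, $\phi$. The errors in Proposition \ref{prop1}(c) then save a power of $X$, even after multiplication by a fixed power of $\cQ$. Let $\cY'$ be obtained from \eqref{Dv} and \eqref{factor} by deleting the factors $\Theta_r$ with $r\ge R_1$. It depends only on the primes $p>y_{R_1}$ and is bounded in $L^4$. By \eqref{Theta} with $R_1$ in place of $R$, we have $\|\cY-\cY'\|_4=o(1)$. Lemma \ref{lem5} with $f=|\cY|^2$ gives the bound for $\bE_I$.

In the same way, for any fixed polynomial $q$,
$$
\bE_\Phi\big(\cY q(\cQ)\big)=\EE^\flat\cY\cdot\int q\,d\mu+o(1).
$$
Polynomials are dense in $L^2(\mu)$, and $\bE_\Phi|\cY|^2$ is bounded. By Cauchy's inequality we may therefore replace $q$ by $\one_I$. Finally, \eqref{factor}, \eqref{Theta}, \eqref{Dv} and dominated convergence give
$$
\EE^\flat\cY=L_0\phi(e^v)+O(e^{v-R})+o(1),
$$
which completes (a).

\medskip
\noindent\emph{Part (b).} We may assume $\epsilon=1$. Let $\Phi_1\ge0$ be smooth, supported in $[\frac12,\frac52]$, and equal to $1$ on $[1,2]$. Proposition 2 of \cite{RS1} states that for $\ell=\ell_1\ell_2^2$ coprime to $N_0$, with $\ell_1$ square-free,
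$$
\sum_dL(\tfrac12,E_d)\chi_d(\ell)\Phi_1\Big(\frac{|d|}X\Big)=C_1X\frac{a(\ell_1)}{\sqrt{\ell_1}}\,b(\ell)+O(X^{7/8+\varepsilon}\ell^{3/8}).
$$
Here $d$ runs over our class, $C_1\ne0$ is a constant, and $b$ is multiplicative with $b(p^j)=1+O(1/p)$.

Since $L(\frac12,E_d)\ge0$, letting $X\to\infty$ shows that $a(\ell_1)b(\ell)/\sqrt{\ell_1}$ is the expectation $\EE'\omega(\ell)$ for some probability measure. By multiplicativity, the $\omega(p)$ are independent under this measure. Their means are $O(p^{-1/2})$, so \eqref{expmom} holds for $\EE'$. Moreover
$$
\EE'L_p(0)^{-1}=1-\frac{a(p)^2b(p)}p+\frac{b(p^2)}p=1-\frac{a(p^2)}p+O(p^{-2}).
$$
Thus \eqref{er} and \eqref{PNT} give $\EE'M_R\ll\prod_{p\le y_R,\,p\nmid N_0}\EE'L_p(0)^{-1}\ll1$. By \eqref{size} the error terms contribute $O(X^{7/8+1/20+\varepsilon})$, and (b) follows by positivity.

\medskip
\noindent\emph{Part (c).} Put $\sigma=W/\cL$. By \eqref{size} and Proposition \ref{prop1}(b), it is enough to prove the bound under $\EE$. Write $(1-\psi(x))e^{-Wx/2}=\int\kappa(t)e^{-itx}dt$, so that $\kappa(t)\ll W^Ae^{-W/20}(1+|t|)^{-A}$. Then
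$$
L(\sigma,\omega)-\mathcal D_W=\int_{\mathbb R}\kappa(t)\,L\Big(\frac{W/2+it}\cL,\omega\Big)dt.
$$
By \eqref{factor} and \eqref{Theta},
$$
\big\|(L(\sigma,\omega)-\mathcal D_W)M_R(\sigma)\big\|_2\ll_RW^{O(1)}e^{-W/20}.
$$
Now consider \eqref{factor} at $s=\sigma$. We have $L_0(\sigma)=L_0+o(1)$, and the product of the $\Theta_r$ is $1+O(e^{-2R^2})$ in $L^2$. Lastly, $\EE L_p(\sigma)$ and $\EE L_p(\sigma)^2$ are both $1+O(p^{-1-2\sigma})$, so that
$$
\|L_>(\sigma)-1\|_2^2\ll_R\sum_{p>y_R}p^{-1-2\sigma}\ll_R\exp(-We^{-R}).
$$
Taking $W$ large in terms of $R$ proves (c).

\end{document}
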